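# The Miller and Mitchell–Richter splittings in motivic homotopy theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rank filtration of $GL_n$, and of every Stiefel variety, splits in the stable motivic homotopy category. The result is integral, holds over any quasi-compact quasi-separated base, and holds equivariantly. Such a splitting of $GL_n$ over a field was conjectured by Gant. The proof uses an algebraic version of the Stiefel combinatorics of Weiss calculus. We also split the affine Grassmannian of $SL_n$ into Thom spectra.

## 1. Introduction

### Known results

Miller [Mi] filtered the manifold of isometries $f:\mathbb C^n\to\mathbb C^{n+w}$ by the rank of $\iota-f$, where $\iota$ is the standard inclusion. He proved that this filtration splits stably. Its $k$-th quotient is the Thom space of $\mathfrak u(K)\oplus\mathrm{Hom}(K,\mathbb C^w)$ over $\mathrm{Gr}_k(\mathbb C^n)$, where $K$ is the tautological bundle. Crabb [Cr] and Schwede [Sch] gave equivariant refinements. Mitchell and Richter obtained a related splitting of $\Omega SU(n)$; see [CM].

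Miller's proof uses Hermitian geometry, and $\mathfrak u(K)$ is only a real vector bundle, so neither carries over directly to algebraic geometry. The best algebraic results I know are the following.

* Building on Williams [Wi] and Röndigs [Rö], Gant [Ga] proved a Miller-type decomposition of the *motive* of $GL_n$ in $\mathbf{DM}(k,R)$, under hypotheses on the field $k$ and the ring $R$. He conjectured that such a splitting exists in $\mathbf{SH}(k)$ [Ga, §1].
* Over an infinite field, Bachmann [Ba] identified the affine Grassmannian $\mathcal Gr_{SL_n}$ with $\Omega_{\mathbb G_m}SL_n$. He computed its motive after inverting the exponential characteristic. In characteristic zero, Asok, Bachmann and Hopkins [ABH] proved an equivalence that gives $\mathcal Gr_{SL_2}\simeq\Omega\Sigma\mathbb P^1$, so James's splitting applies in that case.
* Kleen [Kl] proved the motivic Snaith splitting of $BGL_n$.

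### New results

Let $S$ be a quasi-compact quasi-separated scheme. An $S$-scheme, possibly singular, is regarded as a motivic space through the presheaf it represents on smooth $S$-schemes. For a vector bundle $N$ on $X$, let $\mathrm{Th}(N)\in\mathbf{SH}(X)$ be its Thom spectrum. Write $[k]=\{1,\dots,k\}$.

We first define a replacement for the sphere of $\mathfrak u(K)$. Let $K$ be a vector bundle of rank $k\ge1$ on $X$. For $I\subset[k-1]$, let $p_I:\mathrm{Fl}_I(K)\to X$ be the scheme of flags of subbundles with ranks in $I$. Put
$$D(K)=\Sigma^{-1}\operatorname*{tfib}_{I\subset[k-1]}\,p_{I*}\mathbf 1,\qquad S^{\mathrm{ad}(K)}=\mathrm{Th}(\mathrm{End}\,K)\otimes D(K),$$
where tfib is the total fibre of a cube. Put $D(0)=S^{\mathrm{ad}(0)}=\mathbf 1$.

Let $E$ and $W$ be vector bundles on $S$ of ranks $n$ and $w$. Let $V=E\oplus W$, with inclusion $\iota:E\to V$. The Stiefel scheme $\mathrm{St}$ parametrizes fibrewise injective maps $f:E\to V$. It is filtered by the closed subschemes
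$$F_k=\{f\in \mathrm{St}:\Lambda^{k+1}(\iota-f)=0\},\qquad \emptyset=F_{-1}\subset F_0\subset\dots\subset F_n=\mathrm{St}.$$
For $p:\mathrm{Gr}_k(E)\to S$ with tautological subbundle $K$, set
$$\mathcal M_k=p_\sharp\big(S^{\mathrm{ad}(K)}\otimes \mathrm{Th}\,\mathrm{Hom}(K,W)\big)\in\mathbf{SH}(S).$$

**Theorem A.**

1. Each map $\Sigma^\infty_+F_k\to\Sigma^\infty_+\mathrm{St}$ has a retraction.
2. There are equivalences $\Sigma^\infty(F_k/F_{k-1})\simeq\mathcal M_k$. Hence
$$\Sigma^\infty_+\mathrm{St}\simeq\bigoplus_{k=0}^n\mathcal M_k .$$
3. The object $S^{\mathrm{ad}(K)}$ is invertible. It is Zariski locally the sphere $S^{k^2,\,k(k+1)/2}$.

Parts 1 and 2 also hold for $G$-vector bundles in Hoyois's genuine equivariant category $\mathbf{SH}^G(S)$, under the hypotheses recalled in §2.

Taking $W=0$ gives the splitting of $GL_n$ whose existence Gant conjectured. Gant builds his summands from smooth automorphism bundles. In §6 we show that $F_k/F_{k-1}$ is stably the total cofibre of the cube formed by those bundles.

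Taking $W=\mathcal O$ and $E=\mathcal O^n$ splits $SL_{n+1}$, which is an affine bundle over $\mathrm{St}$. For trivial $E$ and $W$, the summand $\mathcal M_1$ is $\mathbb G_m\wedge(\mathbb P^{n+w-1}/\mathbb P^{w-1})$, and $\mathcal M_n$ is the top cell $S^{n^2+2nw,\;n(n+1)/2+nw}$.

For the second result, let $Q^n_d$ be the Quot scheme of $\mathcal O[t]$-module quotients $\mathcal O[t]^n\to\mathcal K$ that are locally free of rank $d$ over $\mathcal O$.

**Theorem B.** Let $n\geq2$, and let $\Theta_r\in\mathbf{SH}(S)$ be the suspension spectrum of the Thom space of $\mathcal K$ over $Q^{n-1}_r$. Then
$$\Sigma^\infty_+Q^n_d\simeq\bigoplus_{r=0}^d\Theta_r,\qquad \Sigma^\infty_+\mathcal Gr_{SL_n}\simeq\bigoplus_{r\ge0}\Theta_r .$$

By [Ba], this splits $\Sigma^\infty_+\Omega_{\mathbb G_m}SL_n$ over any infinite field. Orthogonal and symplectic groups are not treated here.

### Method

The technical core of Bhattacharya and Hu's equivariant Weiss calculus [BH, §4] is its Stiefel combinatorics, which extends that of Weiss [We]. Stiefel manifolds and spheres of linear maps are related through the poset of nonzero subspaces. The relation is canonical, so it respects group actions.

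We carry this idea into algebraic geometry. A cube of flag schemes replaces the poset, and proper base change replaces the spectral theorem. The result is a finite tower under $\Sigma^\infty_+\mathrm{St}$ that plays the role of its Weiss tower. We then show that $\Sigma^\infty_+F_k$ maps by an equivalence to the $k$-th stage. The idea of splitting a filtration by a Weiss tower is due to Arone [Ar].

The proof of Theorem B uses a similar Grassmannian resolution. It is modelled on the transfer arguments of Mitchell and Priddy [MP]. No theorem of topological Weiss calculus is used as an input.

## 2. Preliminaries

All $S$-schemes are finitely presented. An *affine bundle* is a torsor under a vector bundle. We often omit pullbacks from the notation. We use the following results of Morel–Voevodsky [MV] and Ayoub [Ay], in the generality of [Ho, Theorem 1.1 and §1.3].

* **(S1) Base change.** The functors $p_\sharp$ for smooth $p$, and $p_*$ for projective $p$, commute with base change and satisfy the projection formula.
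* **(S2) Localization.** For a closed immersion $i$ with open complement $j$, there is a cofibre sequence $j_\sharp j^*\to\mathrm{id}\to i_*i^*$.
* **(S3) Homotopy invariance.** For an affine bundle $p$, the counit $p_\sharp p^*\to\mathrm{id}$ is an equivalence.
* **(S4) Duality.** Thom spectra are invertible and multiplicative in short exact sequences. For smooth projective $p$ with relative tangent bundle $T_p$, we have $p_*\simeq p_\sharp(\mathrm{Th}(T_p)^{-1}\otimes-)$.
* **(S5) Purity.** Let $i:Z\to X$ be a closed immersion of smooth schemes over a base, with normal bundle $N$ and structure maps $z$ and $x$. Then $x_\sharp i_*\simeq z_\sharp(\mathrm{Th}(N)\otimes-)$. The equivalence of $X/(X-Z)$ with the Thom space of $N$ is natural for transverse maps of smooth pairs.

By (S1), $D(K)$ and $S^{\mathrm{ad}(K)}$ commute with base change.

Hoyois proves these facts equivariantly under the following hypotheses. The group $G$ is a tame group scheme over a quasi-compact quasi-separated base $B$. If $G$ is not finite, $B$ has the $G$-resolution property. All schemes are finitely presented and $G$-quasi-projective over $B$. Tame groups include finite groups of invertible order, groups of multiplicative type, and reductive groups in characteristic zero. Every construction in §§2–4 is equivariant, so those sections apply verbatim in this setting.

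We need homology with coefficients for singular schemes. Let $H$ be an $S$-scheme, let $A\in\mathbf{SH}(H)$, and let $X$ be a presheaf on $\mathrm{Sm}_S$ with a map to $H$. Define
$$M(X;A)=\operatorname*{colim}_{Y\to X,\ Y\in\mathrm{Sm}_S}(Y\to S)_\sharp\,(A|_Y).$$
Equivalently, $M(X;A)$ corepresents $T\mapsto\lim_{Y\to X}\mathrm{Map}(A|_Y,T|_Y)$. This is the motivic Thom spectrum construction of [BaH, §16].

It preserves colimits in $X$ and is exact in $A$. We have $M(X;\mathbf 1)=\Sigma^\infty_+X$, which we abbreviate to $M(X)$. If $x:X\to S$ is smooth, then $M(X;A)=x_\sharp(A|_X)$. For a closed subscheme $Z$ of a scheme $X$, put
$$M_Z(X;A)=\mathrm{cofib}\big(M(X-Z;A)\to M(X;A)\big).$$

**Lemma 2.1.**

(a) If $q:H'\to H$ is smooth and $A'\in\mathbf{SH}(H')$, then $M(X\times_HH';A')\simeq M(X;q_\sharp A')$, naturally in $X$ and $A'$.

(b) If $Z\subset U\subset X$, with $Z$ closed and $U$ open in $X$, then $M_Z(U;A)\simeq M_Z(X;A)$.

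(c) The map $M(X';A)\to M(X;A)$ is an equivalence if $X'\to X$ is an affine bundle or a *cone*. Here a cone is a closed subscheme of a vector bundle that contains the zero section and is stable under scalar multiplication.

*Proof.* (a) The unit $A'\to q^*q_\sharp A'$ gives a natural map. Both sides preserve colimits in $X$, so we may assume that $X$ is a smooth scheme. The claim is then (S1).

(b) Let $i:Z\to X$ and $a:U\to X$ be the inclusions. By (a) and (S2), $M_Z(X;A)=M(X;i_*i^*A)$. Also $a_\sharp a^*i_*\simeq i_*$ by (S2). Apply (a) again.

(c) For affine bundles, use (a) and (S3). In particular, $M(-;A)$ identifies maps that are $\mathbb A^1$-homotopic over $X$. Scalar multiplication contracts a cone onto its zero section over $X$. ∎

## 3. Algebraic Stiefel combinatorics

Let $H$ be the total space of $\mathrm{Hom}(E,V)$, with universal map $f$. Let $j:\mathrm{St}\to H$ be the open immersion.

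For $I\subset[n]$, let $Z_I\subset H\times_S\mathrm{Fl}_I(E)$ be the closed subscheme where $f$ vanishes on every member of the flag. The projection $\pi_I:Z_I\to H$ is projective, and $Z_\emptyset=H$. Forgetting members of flags makes $I\mapsto\pi_{I*}\mathbf 1$ a cube in $\mathbf{SH}(H)$. Define
$$P_k=\operatorname*{tfib}_{I\subset[k]}\pi_{I*}\mathbf 1 .$$
This gives a tower $P_n\to\dots\to P_0=\mathbf 1\to P_{-1}=0$. Let $L_r$ be the fibre of $P_r\to P_{r-1}$.

Write $\pi_r:Z_r\to H$ for $\pi_{\{r\}}$, so that
$$Z_r=\{(f,K):f|_K=0\}\subset H\times_S\mathrm{Gr}_r(E).$$
We also use this formula for $r=0$.

**Proposition 3.1.** We have $L_r\simeq\pi_{r*}D(K)$ and $P_n\simeq j_\sharp\mathbf 1$.

*Proof.* The first claim is clear for $r=0$. For $r\ge1$, separate the faces of the cube according to whether they contain $r$. This gives
$$L_r\simeq\Sigma^{-1}\operatorname*{tfib}_{I\subset[r-1]}\pi_{I\cup\{r\}*}\mathbf 1 .$$
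The scheme $Z_{I\cup\{r\}}$ is $\mathrm{Fl}_I(K)$ over $Z_r$, naturally in $I$. Since $\pi_{r*}$ is exact, the first claim follows.

Over $\mathrm{St}$, the scheme $Z_I$ is empty for $I\neq\emptyset$. Hence $j^*P_n\simeq\mathbf 1$.

Stratify the complement of $\mathrm{St}$ by the determinantal subschemes $H_r$, for $1\le r\le n$, on which $f$ has rank exactly $n-r$. On $H_r$ the cokernel of $f$ is locally free. So $\ker f$ is a subbundle of rank $r$ whose formation commutes with base change, and $Z_I\times_HH_r=\mathrm{Fl}_I(\ker f)$.

For $r\notin I$, the map $\mathrm{Fl}_{I\cup\{r\}}(\ker f)\to\mathrm{Fl}_I(\ker f)$ is an isomorphism. Indeed, either both schemes are empty, or the additional member of the flag must be $\ker f$. By (S1), every edge of the cube in direction $r$ becomes an equivalence on $H_r$. Thus $P_n|_{H_r}=0$.

By (S2), $P_n$ vanishes on the complement of $\mathrm{St}$, and $P_n\simeq j_\sharp j^*P_n\simeq j_\sharp\mathbf 1$. ∎

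By Lemma 2.1(a), we obtain an equivalence
$$M(X;P_n)\simeq M(X\times_H\mathrm{St}),\tag{3.1}$$
natural in the scheme $X\to H$.

There is a similar formula for the layers. Write $\mathrm{Gr}_r=\mathrm{Gr}_r(E)$ and
$$A_r=D(K)\otimes\mathrm{Th}(\mathrm{Hom}(K,E/K))^{-1}\in\mathbf{SH}(\mathrm{Gr}_r).$$
Factor $\pi_r$ as the closed immersion $i:Z_r\to H\times\mathrm{Gr}_r$ followed by the projection $q$. By (S4) and the projection formula, $L_r\simeq q_\sharp i_*i^*A_r$. Lemma 2.1(a) and (S2) now give
$$M(X;L_r)\simeq M_{X\times_HZ_r}(X\times\mathrm{Gr}_r;A_r),\tag{3.2}$$
naturally in $X\to H$.

Finally, the exact sequence $0\to K\to E\to E/K\to0$ gives
$$A_r\otimes\mathrm{Th}\,\mathrm{Hom}(K,V)\simeq S^{\mathrm{ad}(K)}\otimes\mathrm{Th}\,\mathrm{Hom}(K,W).\tag{3.3}$$

## 4. The splitting

Put $u=\iota-f$, and let $R_k\subset H$ be the closed subscheme $\Lambda^{k+1}u=0$. Thus $R_n=H$ and $R_k\cap\mathrm{St}=F_k$.

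**Proposition 4.1.** If $r>k$, then $M(R_k;L_r)=0$. If $r\le k$, then $M(R_k;L_r)\to M(H;L_r)$ is an equivalence, and both sides are equivalent to $\mathcal M_r$.

*Proof.* If $f|_K=0$, then $u|_K=\iota|_K$ is injective, so $u$ has rank at least $r$. Hence $R_k\times_HZ_r$ is empty for $r>k$. The first claim follows from (3.2).

Now let $r\le k$. Let $N$ be the total space of $\mathrm{Hom}(K,V)$ over $\mathrm{Gr}_r$, and consider
$$\rho_k:R_k\times\mathrm{Gr}_r\to N,\qquad (f,K)\mapsto(K,f|_K).$$
The preimage of the zero section is $R_k\times_HZ_r$.

Let $\Omega\subset N$ be the open set of pairs $(K,a)$ for which $v=\iota|_K-a$ is fibrewise injective. It contains the zero section. By (3.2) and Lemma 2.1(b),
$$M(R_k;L_r)\simeq M_{\rho_k^{-1}(0)}(\rho_k^{-1}\Omega;A_r).$$

We claim that $\rho_k^{-1}\Omega$ is an affine bundle over a cone over $\Omega$.

A point of $H\times\mathrm{Gr}_r$ above $(K,a)\in\Omega$ is the same as an extension $u:E\to V$ of $v$. Such an extension induces a map $\bar u:E/K\to V/vK$. The morphism $u\mapsto\bar u$, with values in the vector bundle $\mathrm{Hom}(E/K,V/vK)$ over $\Omega$, is a torsor under $\mathrm{Hom}(E/K,vK)$. In local bases,
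$$u=\begin{pmatrix}1_r&*\\0&\bar u\end{pmatrix}.$$
So the $(k+1)$-minors of $u$ generate the same ideal as the $(k-r+1)$-minors of $\bar u$. Since $k\ge r$, the latter are homogeneous of positive degree, and they define a cone. This proves the claim.

Apply Lemma 2.1(c) over $\Omega$ and over the complement of its zero section. It shows that $\rho_k$ induces an equivalence
$$M(R_k;L_r)\xrightarrow{\ \simeq\ }M_0(\Omega;A_r).$$
The target does not depend on $k$, and $\rho_k$ is the restriction of $\rho_n$. Hence $M(R_k;L_r)\to M(H;L_r)$ is an equivalence. Finally,
$$M_0(\Omega;A_r)\simeq M_0(N;A_r)\simeq M(\mathrm{Gr}_r;A_r\otimes\mathrm{Th}(N))\simeq\mathcal M_r$$
by Lemma 2.1(b), the projection formula and (3.3). ∎

**Proof of Theorem A, parts 1 and 2.** Put $T_k=M(H;P_k)$. By (3.1) there is a commutative square
$$\begin{array}{ccc}
M(F_k)=M(R_k;P_n)&\longrightarrow&M(H;P_n)=M(\mathrm{St})\\
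\downarrow&&\downarrow\\
M(R_k;P_k)&\longrightarrow&T_k .
\end{array}$$
The fibre of the left map is a finite extension of the objects $M(R_k;L_r)$ with $r>k$. These vanish by Proposition 4.1. The bottom map is an equivalence on each layer $L_r$ with $r\le k$, by the same proposition. Hence the composite
$$M(F_k)\to M(\mathrm{St})\to T_k$$
is an equivalence. This proves part 1.

Applying this to $k-1$ shows that the composite $M(F_{k-1})\to M(F_k)\simeq T_k\to T_{k-1}$ is an equivalence. So $M(F_{k-1})\to M(F_k)$ is split injective, with cofibre
$$\mathrm{fib}(T_k\to T_{k-1})=M(H;L_k)\simeq\mathcal M_k .$$
Part 2 follows by induction on $k$. ∎

## 5. The adjoint sphere

Part 3 is a motivic form of the Solomon–Tits theorem.

**Proof of Theorem A, part 3.** The object $D(K)$ is a finite limit of dualizable objects, so it is dualizable. It is invertible exactly when its evaluation map is an equivalence, which is a Zariski local condition. By base change, it therefore suffices to treat $K=\mathcal O^k$ over $\operatorname{Spec}\mathbb Z$, with $k\geq 1$.

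The Schubert cells $C^I_\sigma\cong\mathbb A^{\ell(\sigma)}$ of $\mathrm{Fl}_I$ are indexed by the permutations $\sigma\in\mathfrak S_k$ whose descent set $\mathrm{Des}(\sigma)$ lies in $I$. For $I\subset J$, the projection $\mathrm{Fl}_J\to\mathrm{Fl}_I$ maps $C_\sigma^J$ isomorphically onto $C^I_\sigma$ if $\mathrm{Des}(\sigma)\subset I$. Otherwise it maps $C^J_\sigma$ into a cell of smaller dimension.

Choose a total order on $\mathfrak S_k$ that refines length. Let $\mathrm{Fl}_I^{\le\sigma}$ be the reduced closed union of the cells with index at most $\sigma$. The projections preserve these subschemes. This gives a finite filtration of the cube $I\mapsto p_{I*}\mathbf 1$.

By (S2), the graded cube indexed by $\sigma$ has the following value at $I$:

* the compactly supported cohomology $S^{-2\ell(\sigma),-\ell(\sigma)}$ of $C^I_\sigma$, if $\mathrm{Des}(\sigma)\subset I$;
* zero otherwise.

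Its edges between nonzero vertices are equivalences. Indeed, the preimage of $C^I_\sigma$ in $\mathrm{Fl}_J^{\le\sigma}$ is exactly $C^J_\sigma$, which maps to it isomorphically.

If some $i\in[k-1]$ is not a descent of $\sigma$, then all edges in direction $i$ are equivalences, and the total fibre vanishes. Only the longest permutation remains. It has length $\ell=k(k-1)/2$, and its cube is nonzero only at $I=[k-1]$. Therefore
$$D(\mathcal O^k)\simeq\Sigma^{-1}\Sigma^{-(k-1)}S^{-2\ell,-\ell}=S^{-k^2,-\ell}.$$
Tensoring with $\mathrm{Th}(\mathrm{End}\,\mathcal O^k)=S^{2k^2,k^2}$ gives $S^{k^2,k(k+1)/2}$. ∎

*Remark (not used in the proofs).* By the spectral theorem, the topological poset of proper nonzero subspaces of a Hermitian space $K$ realizes to the unit sphere of traceless Hermitian operators. Thus $D(K)$ is an algebraic form of $S^{-\mathrm{Herm}(K)}$. The definition of $S^{\mathrm{ad}(K)}$ reflects the decomposition $\mathrm{End}(K)=\mathfrak u(K)\oplus\mathrm{Herm}(K)$.

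## 6. Smooth models for the summands

Fix $0\le m\le n$. For $I\subset\{0,\dots,m-1\}$, write $I\cup\{m\}=\{a_1<\dots<a_l\}$. Let $\bar B_I$ be the smooth scheme parametrizing

* a decomposition $E=E_1\oplus\dots\oplus E_{l+1}$ with $\operatorname{rank}(E_1\oplus\dots\oplus E_i)=a_i$, and
* a linear map $g:E_1\to E_1\oplus W$.

Extending $g$ by the identity gives a map $\bar B_I\to R_{a_1}\subset H$. Let $B_I$ be the preimage of $\mathrm{St}$.

Deleting $a_i$ from $I$ merges $E_i$ with $E_{i+1}$, and extends $g$ by the identity when $i=1$. These maps form a cube over $H$. When $W=0$ and $E=\mathcal O^n$, the $B_I$ and the maps between them are the automorphism bundles and maps of [Ga, §3].

Define $X_m$ to be the total cofibre of $I\mapsto(B_I)_+$. The vertex $B_\emptyset$ maps to $F_m$, and all other vertices map to $F_{m-1}$. So there is a natural map $X_m\to F_m/F_{m-1}$.

**Proposition 6.1.** This map is a stable equivalence. Hence $\Sigma^\infty_+\mathrm{St}\simeq\bigoplus_{m=0}^n\Sigma^\infty X_m$.

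*Proof.* By (3.1), it suffices to prove for each $r$ that
$$\operatorname*{tcofib}_I M(\bar B_I;L_r)\longrightarrow\mathrm{cofib}\big(M(R_{m-1};L_r)\to M(R_m;L_r)\big)\tag{6.1}$$
is an equivalence.

The subscheme $\bar B_I\times_HZ_r$ of $\bar B_I\times\mathrm{Gr}_r$ is defined by the conditions $K\subset E_1$ and $g|_K=0$. If $a_1<r$ it is empty, and $M(\bar B_I;L_r)=0$.

If $a_1\ge r$, forgetting $g$ and the splitting of the flag makes it an iterated affine bundle over $\mathrm{Fl}_{I\cup\{r,m\}}(E)$. In particular it is smooth over $\mathrm{Gr}_r$. Its codimension is
$$r(n-a_1)+r(a_1+w)=r(n+w).$$
It is therefore the transverse zero scheme of the section $f|_K$ of $\mathrm{Hom}(K,V)$. By (3.2), purity over $\mathrm{Gr}_r$, and (S3),
$$M(\bar B_I;L_r)\simeq M\big(\mathrm{Fl}_{I\cup\{r,m\}}(E);\,A_r\otimes\mathrm{Th}\,\mathrm{Hom}(K,V)\big).$$
By naturality of purity, edges between such vertices correspond to projections of flag schemes. Likewise the map to $M(H;L_r)$ corresponds to the projection to $\mathrm{Gr}_r$. There are three cases.

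* If $r>m$, both sides of (6.1) vanish.
* If $r<m$, every edge in direction $r$ is an equivalence, so the source vanishes. The target vanishes by Proposition 4.1.
* If $r=m$, only the vertex $I=\emptyset$ contributes, and $M(\bar B_\emptyset;L_m)\to M(H;L_m)$ is an equivalence. Proposition 4.1 then shows that (6.1) is an equivalence. ∎

## 7. Proof of Theorem B

Write $Q_d=Q_d^n$, and let $\Lambda\subset\mathcal O[t]^n$ be the kernel of the universal quotient.

The frame bundle of $\mathcal K$ over $Q_d$ is an open subscheme of an affine space. It consists of the tuples $(x,v_1,\dots,v_n)\in\mathrm{End}(\mathcal O^d)\times(\mathcal O^d)^n$ such that the $v_i$ generate $\mathcal O^d$ under $x$. In particular $Q_d$ is smooth.

Let $e\in\mathcal K$ be the image of the last basis vector, and put $\mathcal C=\mathcal K/\mathcal O[t]e$. Let $U_r\subset Q_d$ be the open set where the fibres of $\mathcal C$ have dimension at most $r$. Thus $U_{-1}=\emptyset$ and $U_d=Q_d$.

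### Step 1: Gysin maps

Fix $0\le r\le d$. Let $\mathbf G\to Q_d$ be the Grassmann bundle of rank $r$ quotients $\mathcal K\to\mathcal K''$, with kernel $\mathcal K'$. Its relative tangent bundle is $\mathcal T=\mathrm{Hom}(\mathcal K',\mathcal K'')$.

Let $Y_r\subset\mathbf G$ be defined by $t\mathcal K'\subset\mathcal K'$ and $e\in\mathcal K'$. It is the zero scheme of a section of $\mathcal T\oplus\mathcal K''$. On the bundle of frames adapted to $\mathcal K'$, these equations say that certain distinct entries of $(x,v_n)$ vanish. So $Y_r$ is smooth, with normal bundle $\mathcal T\oplus\mathcal K''$.

Let $\pi:Y_r\to Q_d$ be the projection. By (S4) and (S5),
$$M(Q_d;\pi_*A)\simeq M(Y_r;A\otimes\mathrm{Th}\,\mathcal K'')\tag{7.1}$$
naturally in $A\in\mathbf{SH}(Y_r)$.

On $Y_r$, the module $\mathcal K''$ is a quotient of $\mathcal O[t]^{n-1}$. This gives a map $Y_r\to Q_r^{n-1}$. Define
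$$\gamma_r:M(Q_d)\to M(Q_d;\pi_*\mathbf 1)\simeq M(Y_r;\mathrm{Th}\,\mathcal K'')\to\Theta_r .$$
For an open $U\subset Q_d$, apply (7.1) and the projection formula to the extension by zero of $\mathbf 1$ from $\pi^{-1}U$. This shows that the restriction of $\gamma_r$ to $M(U)$ is
$$M(U)\to M(U;\pi_*\mathbf 1)\simeq M(\pi^{-1}U;\mathrm{Th}\,\mathcal K'')\to\Theta_r.\tag{7.2}$$

### Step 2: splitting $Q_d$

Put $Y_r^\circ=\pi^{-1}U_r$. On $U_r$, the module $\mathcal C$ is locally generated by $r$ elements. After any base change, a surjection from $\mathcal C$ onto a rank $r$ vector bundle is therefore an isomorphism.

So $Y_r^\circ$ represents the subfunctor of $U_r$ on which $\mathcal C$ is locally free of rank $r$. The map $Y_r^\circ\to U_r$ is a proper monomorphism, hence a closed immersion. Its complement is $U_{r-1}$.

A point of $Y_r^\circ$ amounts to the following data:

* a point of $Q_r^{n-1}$, whose kernel $\Lambda''$ is the projection of $\Lambda$ to $\mathcal O[t]^{n-1}$;
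* a monic polynomial $h$ of degree $d-r$, for which $\mathcal O[t]e\cong\mathcal O[t]/h$;
* an $\mathcal O[t]$-linear map $\Lambda''\to\mathcal O[t]/h$, whose graph has preimage $\Lambda$ in $\mathcal O[t]^n$.

Since $\Lambda''$ is a vector bundle on the affine line, $Y_r^\circ$ is a vector bundle over $Q_r^{n-1}\times\mathbb A^{d-r}$.

Take $U=U_r$ in (7.2). The last map is then an equivalence by (S3). So (S2) gives a cofibre sequence
$$M(U_{r-1})\to M(U_r)\xrightarrow{\gamma_r}\Theta_r .$$
By induction on $r$, the map $(\gamma_0,\dots,\gamma_r):M(U_r)\to\bigoplus_{i\le r}\Theta_i$ is an equivalence. This proves the first formula of Theorem B. It also shows that each map $M(U_r)\to M(Q_d)$ has a retraction.

### Step 3: stabilization

Let $\delta=\mathrm{diag}(1,\dots,1,t)$, and define $s:Q_d\to Q_{d+1}$ by $\Lambda\mapsto\delta\Lambda$. This does not change $\mathcal C$. So for $r\le d$, the pair $(U_r,Y_r^\circ)$ for $Q_d$ is the scheme-theoretic preimage of the corresponding pair for $Q_{d+1}$. Both are smooth pairs of codimension $r$, so the map between them is transverse.

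The normal bundle $\nu$ of $Y_r^\circ$ in $U_r$ lies in an exact sequence
$$0\to\mathcal T\to\mathcal T\oplus\mathcal K''\to\nu\to0 .$$
Hence $\mathrm{Th}(\nu)\simeq\mathrm{Th}(\mathcal K'')$ is pulled back from $Q_r^{n-1}$. Both schemes $Y_r^\circ$ are iterated vector bundles over $Q_r^{n-1}$, and $s$ commutes with their projections to it. By (S5) and (S3), $s$ induces an equivalence on $M(U_r)/M(U_{r-1})$ for each $r\le d$.

Thus $s$ identifies $M(Q_d)$ with $M(U_d)$, where now $U_d\subset Q_{d+1}$. By Step 2, $M(s)$ is split injective with cofibre $\Theta_{d+1}$. It follows that
$$\operatorname*{colim}_s M(Q_d)\simeq\bigoplus_{r\ge0}\Theta_r.\tag{7.3}$$

The scalar matrix $t$ is a product of $n$ conjugates of $\delta$ by elements of $SL_n(\mathbb Z)$. These elements are products of elementary matrices, so they act on each $Q_d$ by maps $\mathbb A^1$-homotopic to the identity. Hence $\Lambda\mapsto t\Lambda$ is $\mathbb A^1$-homotopic to $s^n$. The left side of (7.3) is therefore $M(Q_\infty)$, where
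$$Q_\infty=\operatorname{colim}\big(Q_0\xrightarrow{t}Q_n\xrightarrow{t}Q_{2n}\to\cdots\big).$$

### Step 4: comparison with the affine Grassmannian

Let $\mathcal B(Y)$ be the groupoid of pairs $(\mathcal F,\alpha)$, where $\mathcal F$ is a rank $n$ vector bundle on $\mathbb P^1_Y$ of fibrewise degree zero and $\alpha$ trivializes $\mathcal F$ along $\infty$. The line bundle $\det\mathcal F$ has a unique trivialization $\omega$ extending $\det\alpha$. Put $\mathbb D=\mathbb P^1-\{0\}$, the affine line with coordinate $t^{-1}$.

We show that $\mathcal Gr_{SL_n}$ and $Q_\infty$ are both motivically equivalent to $\mathcal B$. We use the following criterion, which follows from universality of colimits of presheaves and Zariski descent. A map to $\mathcal B$ is a motivic equivalence if its pullback to every smooth $Y\to\mathcal B$ is, Zariski locally on $Y$, $\mathbb A^1$-contractible over $Y$.

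*The affine Grassmannian.* By Beauville–Laszlo gluing [BL], $\mathcal Gr_{SL_n}$ classifies $SL_n$-bundles on $\mathbb P^1$ with a trivialization over $\mathbb D$. Its fibre over $(\mathcal F,\alpha)$ consists of the trivializations $\beta$ of $\mathcal F|_{\mathbb D}$ with $\beta|_\infty=\alpha$ and $\det\beta=\omega$.

Horrocks's theorem [Hor] says that a vector bundle on the projective line over a local ring is free on the affine line. So $\mathcal F|_{\mathbb D}$ has a trivialization Zariski locally on $Y$. Rescaling one basis vector, and then applying a constant matrix, arranges the two conditions.

The fibre is therefore locally $Y\times\Gamma$, where
$$\Gamma=\ker\big(SL_n(\mathcal O[t^{-1}])\to SL_n(\mathcal O)\big).$$
The substitution $t^{-1}\mapsto\lambda t^{-1}$, for $\lambda\in\mathbb A^1$, contracts $\Gamma$. So $\mathcal Gr_{SL_n}\to\mathcal B$ is a motivic equivalence.

*The Quot schemes.* To a point of $Q_{mn}$, attach the bundle
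$$\mathcal F=\ker(\mathcal O^n_{\mathbb P^1}\to\mathcal K)\otimes\mathcal O(m\cdot0).$$
This identifies $Q_{mn}$ with the functor of triples $(\mathcal F,\alpha,\psi)$, where $(\mathcal F,\alpha)\in\mathcal B$ and $\psi:\mathcal F\to\mathcal O(m\cdot0)^n$ restricts to $\alpha$ at $\infty$. Indeed, any such $\psi$ is an injective map of sheaves on each fibre of $\mathbb P^1_Y\to Y$. Its cokernel is therefore finite locally free of rank $mn$ over $Y$, and is supported away from $\infty$.

Multiplication by $t$ corresponds to the inclusion $\mathcal O(m\cdot0)\subset\mathcal O((m+1)\cdot0)$. Hence the fibre of $Q_\infty\to\mathcal B$ consists of all homomorphisms $\psi:\mathcal F|_{\mathbb D}\to\mathcal O_{\mathbb D}^n$ with $\psi|_\infty=\alpha$.

For affine $Y$, such a homomorphism $\psi_0$ exists because $\mathcal F|_{\mathbb D}$ is projective. The homotopy $\lambda\psi+(1-\lambda)\psi_0$ contracts the fibre over $Y$. So $Q_\infty\to\mathcal B$ is also a motivic equivalence.

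Thus $M(\mathcal Gr_{SL_n})\simeq M(Q_\infty)$, and (7.3) completes the proof of Theorem B. ∎
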